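# Convergence to equilibrium for the hyperbolic $\Phi^4_3$-model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the damped cubic wave equation on $\mathbb T^3$, driven by space-time white noise, relaxes to its Gibbs measure faster than any power of time, with constants that survive the removal of the ultraviolet cutoff. In particular, every continuum limit of the stationary dynamics is strongly mixing.

The obstacle is that the renormalized force has no limit at a fixed time. We use the caloric representation of Bringmann, Deng, Nahmod, and Yue to show that the divergent part of the force averages out along trajectories. The same representation shows that the rest of the force is almost determined by a noisy observation of the field. A multi-scale hypocoercivity argument then combines these two facts.

## 1. Introduction

The subject of this article is the long-time behavior of the stochastic damped wave equation

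$$
(\partial_t^2+\partial_t+1-\Delta)\phi=-:\!\phi^3\!:-\,\infty\cdot\phi+\sqrt2\,\xi,\qquad (t,x)\in\mathbb R\times\mathbb T^3, \tag{1.1}
$$

where $\xi$ is space-time white noise. This is the Langevin equation with inertia for the $\Phi^4_3$-energy, known in physics as canonical stochastic quantization [RSS]. Formally, it preserves the product $\mu$ of the $\Phi^4_3$-measure in $\phi$ and spatial white noise in $\partial_t\phi$. To serve as a quantization scheme, it must also bring the system to $\mu$. We first state our result informally; the precise statement is Theorem 1.2.

**Theorem 1.1** (Convergence to equilibrium, formal version). *Under the dynamics of (1.1), the expectation of any bounded observable converges in $L^2(\mu)$ to its Gibbs average, faster than any power of time.*

The noise in (1.1) acts only on the velocity. It reaches the position only through the Hamiltonian flow, which is as singular as the undamped cubic wave equation.

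### 1.1. Earlier results

The parabolic $\Phi^4_3$-model was constructed by Hairer [H]. It preserves the $\Phi^4_3$-measure [HM], has no other invariant measure [HS], and satisfies a log-Sobolev inequality [BD].

For hyperbolic models, invariant dynamics have been constructed for polynomial and exponential interactions in two dimensions [GKOT, FZ] and for the quadratic equation in three dimensions [OOT]. Bringmann, Deng, Nahmod, and Yue [BDNY] proved that the undamped cubic wave equation on $\mathbb T^3$ preserves $\mu$. They do not study relaxation.

The closest results on relaxation are due to Tolomeo. He proved unique ergodicity in one dimension [T1] and ergodicity of the hyperbolic $P(\Phi)_2$-model [T2]. In both cases the Gibbs measure has a density with respect to a Gaussian measure. This is false for (1.1), and we know of no earlier ergodicity result for that equation.

### 1.2. Earlier ideas and methods

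*Hypocoercivity.* Modern proofs of relaxation for kinetic equations test the equation against $p\cdot V(\phi)$, where $p$ is the velocity and $V$ solves a divergence equation [DMS, AAMN, CLW]. They bound $\nabla V$ through an assumption on the Hessian of the potential. Versions based on weak Poincaré inequalities are in [GW]. We keep the form of the test function, but make no assumption on the Hessian.

*The caloric representation.* In [BDNY], a sample of the $\Phi^4_3$-measure is written as a Gaussian field, a cubic chaos built from the heat equation, and a remainder in $H^{1-}$. We use this representation, the resulting heat-wave objects, and the symmetrization that identifies the mass counterterm [BDNY, Subsection 6.3].

*Stochastic localization.* We reveal the field gradually through Gaussian observations. This device goes back to Eldan [E] and is closely related to the Polchinski flow [BBD].

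### 1.3. Setting and main result

We use normalized Lebesgue measure on $\mathbb T^3$, and write $e_n=e^{in\cdot x}$ and $A=1-\Delta$. Frequency scales are dyadic. Let $P_L$ be the projection onto $|n|_\infty\le L$, let $E_L$ be the space of real functions in its range, and write $\phi_L=P_L\phi$. Wick powers of $\phi_L$ are taken with variance $\sigma_L=\sum_{|n|_\infty\le L}\langle n\rangle^{-2}$. As in [BDNY], set

$$
F_L(\phi)=P_L\big(:\!\phi_L^3\!:+\gamma_L\phi_L\big),\qquad 
\gamma_L=6\sum_{\substack{j+k+l=0\\ |j|_\infty,|k|_\infty,|l|_\infty\le L}}\langle j\rangle^{-2}\langle k\rangle^{-2}\langle l\rangle^{-2}.
$$

Let $H_N$ be the quartic polynomial on $E_N$ with $\nabla H_N=A\phi+F_N$, and let $\nu_N\propto e^{-H_N}d\phi$. These measures converge weakly to the $\Phi^4_3$-measure $\nu$; see [BG] and [BDNY, Subsection 1.3]. Let $\mu_N$ be the product of $\nu_N$ and the standard Gaussian measure on $E_N$. It is invariant for

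$$
d\phi=p\,dt,\qquad dp=-(A\phi+F_N(\phi)+p)\,dt+\sqrt2\,P_N\,dW, \tag{1.2}
$$

where $\partial_tW=\xi$. We denote the Markov semigroup of (1.2) by $\mathsf P^N_t$.

**Theorem 1.2** (Convergence to equilibrium, rigorous version). *For every $m\ge1$ there is a constant $C_m$ with the following properties.*

*(i) For all $t\ge1$,*

$$
\limsup_{N\to\infty}\ \sup_{|\Phi|\le1}\ \big\|\mathsf P_t^N\Phi-\mu_N(\Phi)\big\|_{L^2(\mu_N)}\le C_mt^{-m}.
$$

*(ii) The laws of the stationary solutions $\phi^N$ of (1.2) are tight in $C(\mathbb R;H^{-2})$. Every limit point $\phi$ is stationary, has marginal $\nu$, and solves (1.1) in the sense of distributions, with nonlinearity $\lim_{L\to\infty}F_L(\phi)$. Moreover,*

$$
|\mathbb P(\mathcal A\cap\mathcal B)-\mathbb P(\mathcal A)\mathbb P(\mathcal B)|\le C_mt^{-m}
$$

*for all $t\ge 1$, $\mathcal A\in\sigma(\phi_s:s\le0)$, and $\mathcal B\in\sigma(\phi_s:s\ge t)$.*

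The observables in (i) are only measurable and may depend on all frequencies up to $N$. By duality, (i) gives convergence in total variation from any initial laws whose densities are bounded in $L^2(\mu_N)$. The solutions in (ii) are obtained by compactness, in the spirit of [GJ, OT].

### 1.4. Main ideas

Heuristically, each dyadic scale adds one unit of variance to every Fourier mode of $F_N$. A purely fixed-time argument should therefore lose a factor $\log N$. Three steps avoid this loss.

*Averaging of the force.* The contribution of the scale $M$ to a low mode oscillates at time frequency about $M$. A normal form removes it, at the price of a quintic term. The caloric representation shows that the quintic term cancels the increment of the mass counterterm, up to a small error. Thus, in any computation at scale $K$, we may replace $F_N$ by $F_L$, where $L$ is a power of $K$.

*Conditional concentration.* Suppose that we observe the modes up to $K$ with precision $1/K$. The conditional covariance of the linear force then has size $K^2$. We show that the conditional covariance of $F_L$ is at most $K^{8/5}$, so the nonlinearity is a perturbation at each scale.

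*A multi-scale test field.* An observable that loses little variance nearly satisfies the integration by parts identities of a constant function. We test these identities against a vector field built from the martingale increments of the observable. This shows that the observable is essentially a function of a coarse observation. For such functions the known Poincaré inequality applies.

### 1.5. Open problems

We do not prove a spectral gap, since our estimates fail on rare large-field events. We also do not prove pathwise uniqueness for (1.1), and we do not treat initial laws that are singular with respect to $\mu$.

### 1.6. Overview of the paper

Section 2 collects the results that we quote. Section 3 states two main estimates and deduces Theorem 1.2 from them. Section 4 treats the stochastic objects, and Section 5 proves the main estimates.

## 2. Preliminaries

### 2.1. Notation

We write $|\cdot|$ for the $L^2(\mathbb T^3)$-norm, and $f\cdot g=\int fg$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm and $\|\cdot\|_{\rm op}$ is the operator norm. For random quantities, $\|V\|^2=\mathbb E|V|^2$. For vector fields on $(E_N,\nu_N)$, we set $\|V\|_1=\|V\|+\|\nabla V\|$. If $K>N$, then $P_K$ and $E_K$ mean $P_N$ and $E_N$. Implicit constants never depend on $N$ or on any other frequency scale.

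### 2.2. Two results on the Gibbs measure

Let $X^\flat$ be the stationary solution of $(\partial_s+A)X^\flat=\sqrt2P_N\xi'$, where $\xi'$ is an auxiliary space-time white noise. Set

$$
X=X^\flat(0),\qquad Y=\int_{-\infty}^0e^{sA}P_N:\!X^\flat(s)^3\!:ds .
$$

**Proposition 2.1** (Caloric representation, [BDNY, Subsections 3.1 and 6.1]). *For every sufficiently small $\epsilon>0$ there is $c>0$ with the following property. For all $N$ and $R\ge1$, there is a random $\Psi\in E_N$ such that $X-Y+\Psi$ has law $\nu_N$ and*

$$
\mathbb P(\|\Psi\|_{H^{1-\epsilon}}>R)\le c^{-1}\exp(-cR^c).
$$

In particular, all moments of $\|\phi\|_{H^{-1}}$ under $\nu_N$ are bounded uniformly in $N$.

**Proposition 2.2** (Poincaré inequality, [BD]). *For bounded Lipschitz functions $g$ of finitely many Fourier modes, $\operatorname{Var}_\nu(g)\lesssim\mathbb E_\nu|\nabla g|^2$.*

In [BD], the stronger log-Sobolev inequality is proved uniformly for the lattice approximations, for every mass and coupling in finite volume. It passes to their limit. Here we use the standard fact that this limit is $\nu$, after a finite shift of the mass. Indeed, both measures are invariant for the parabolic $\Phi^4_3$-model [H, HM, ZZ], which is uniquely ergodic [HS]. Proposition 2.2 enters only in Subsection 3.4.

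### 2.3. Gaussian observations

A real even Fourier multiplier $S$ on $E_N$ is *$K$-admissible* if $0\le S\le8K^2P_K$ and $A+S\ge K^2/4$. Let $\phi\sim\nu_N$, let $\eta\sim\mathcal N(0,S)$ be independent of $\phi$, and set $y=S\phi+\eta$. We write $\mathbb E_y$, $\operatorname{Var}_y$, and $\operatorname{Cov}_y$ for conditioning on $y$. Define

$$
D_L=(A+S)\phi-y+F_L(\phi),\qquad \delta_LV=(A\phi+F_L)\cdot V-\operatorname{div}V .
$$

The conditional density of $\phi$ is proportional to $\exp(-H_N+y\cdot\phi-\frac12\phi\cdot S\phi)$. Integration by parts gives

$$
\mathbb E_yD_N=0,\qquad\mathbb E_y[D_N\otimes\phi]=\mathrm{Id}. \tag{2.1}
$$

Let $v:E_K\to E_K$ be bounded and measurable, and set $V(\phi)=\mathbb E[v(y)|\phi]$. Differentiating the Gaussian kernel gives $\nabla V_i=\mathbb E[v_i\eta|\phi]$. Together with Bessel's inequality, this yields

$$
\delta_LV=\mathbb E[v\cdot D_L|\phi],\qquad|\nabla V|^2\lesssim K^2\,\mathbb E\big[|v|^2\big|\phi\big],\qquad|\nabla^2V|\lesssim K^2\sup|v|. \tag{2.2}
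$$

## 3. Convergence to equilibrium

### 3.1. Main estimates

**Proposition 3.1** (Averaging of the force). *Let $(\phi_t,p_t)$ be the stationary solution of (1.2). For $L\le N$ and $|n|_\infty\le L^{1/20}$,*

$$
\sup_{0\le t\le1}\Big\|\int_0^t(F_N-F_L)(\phi_s)\cdot e_{-n}\,ds\Big\|\lesssim L^{-1/500}.
$$

**Proposition 3.2** (Conditional concentration). *Fix an integer $B\ge1$. Let $L=\min(K^B,N)$ and let $S$ be $K$-admissible. For every $q<\infty$,*

$$
\mathbb E|P_KF_L|^q\lesssim K^{2q},\qquad\mathbb P\big(\|\operatorname{Cov}_y(P_KF_L)\|_{\rm op}>K^{8/5}\big)\lesssim K^{-q}.
$$

For the rest of this section, $L=\min(K^B,N)$, where $K$ is the scale under consideration. In error terms $K^{-m}$, the exponent $m$ may change from line to line. It can always be made arbitrarily large by increasing $B$.

**Corollary 3.3.** *Let $\chi\in C^1([0,1])$, and let $V:E_N\to E_K$ be $C^1$ with $\|V\|_1<\infty$. Then*

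$$
\mathbb E\Big|\int_0^1\chi(t)\,\big(V\cdot(F_N-F_L)\big)(\phi_t)\,dt\Big|\lesssim_\chi K^{-m}\|V\|_1. \tag{3.1}
$$

*In particular, $|\mathbb E_{\nu_N}V\cdot(F_N-F_L)|\lesssim K^{-m}\|V\|_1$.*

*Proof.* By Proposition 3.1, the primitive of $P_K(F_N-F_L)(\phi_t)$ has norm $O(K^{-m})$ at each time. Integrate by parts in $t$. The derivative of $V(\phi_t)$ is $\nabla V(\phi_t)p_t$, whose norm is $\|\nabla V\|$. The last claim follows by taking $\chi=1$ and using stationarity. ∎

**Lemma 3.4** (Good observations). *Let $S$ be $K$-admissible. Then $\mathbb E|\mathbb E_yP_KD_L|\lesssim K^{-m}$. Moreover, there is a $y$-measurable event $\mathcal G$ of probability $1-O(K^{-m})$ on which*

$$
\|\operatorname{Cov}_y(P_KF_L)\|_{\rm op}\le K^{8/5},\quad\|\operatorname{Cov}_y(P_K\phi)\|_{\rm op}\lesssim K^{-2},\quad\|\mathbb E_y[P_KD_L\otimes P_KD_L]\|_{\rm op}\lesssim K^2.
$$

*Proof.* Put $R=P_K(F_N-F_L)$. Apply the last claim of Corollary 3.3 to $\mathbb E[v|\phi]$ and to its products with the coordinates of $P_K\phi$, where $|v|\le1$. By (2.2) and duality,

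$$
\mathbb E|\mathbb E_yR|+\mathbb E|\mathbb E_y[R\otimes P_K\phi]|\lesssim K^{-m}.
$$

The first claim follows, since $\mathbb E_yP_KD_L=-\mathbb E_yR$ by (2.1).

Let $\mathcal G$ be the event on which the first of the three bounds holds and $|\mathbb E_yR|+|\operatorname{Cov}_y(R,P_K\phi)|\le1$. It has the required probability by Proposition 3.2 and Markov's inequality. With $\Sigma=\operatorname{Cov}_y(P_K\phi)$, (2.1) gives

$$
(A+S)\Sigma+\operatorname{Cov}_y(P_KF_L+R,P_K\phi)=\mathrm{Id}.
$$

On $\mathcal G$ we obtain $K^2\|\Sigma\|_{\rm op}\lesssim1+K^{4/5}\|\Sigma\|_{\rm op}^{1/2}$, which implies the second bound. The third follows from the first two and the bound on the conditional mean. ∎

### 3.2. Almost conserved observables

Fix a real observable with $|\Phi|\le1$. Write $\Phi_t=\mathsf P^N_t\Phi$ and $\theta^2=\|\Phi\|^2-\|\Phi_1\|^2$.

**Lemma 3.5.** *There is a function $f(\phi)$ with $|f|\le1$ and $\|\Phi-f\|\lesssim\theta$ that has the following properties. If $V$ is bounded and has a bounded continuous gradient, then*

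$$
|\mathbb E[f\,\delta_NV]|\lesssim\theta\|V\|_1. \tag{3.2}
$$

*If $V$ also takes values in $E_K$, then*

$$
|\mathbb E[f\,V\cdot(F_N-F_L)]|\lesssim K^{-m}\|V\|_1. \tag{3.3}
$$

*Proof.* The generator of (1.2) is $\mathcal L=\mathcal T+\mathcal O$, where

$$
\mathcal T=p\cdot\nabla_\phi-\nabla H_N\cdot\nabla_p,\qquad\mathcal O=\Delta_p-p\cdot\nabla_p.
$$

Its adjoint is $-\mathcal T+\mathcal O=\mathcal R\mathcal L\mathcal R$, where $\mathcal R$ reverses the velocity. The energy inequality gives $\int_0^1\|\nabla_p\Phi_t\|^2dt\le\theta^2$. By the Gaussian Poincaré inequality, $d(t)=\|\Phi_t-\mathcal R\Phi_t\|$ satisfies $\int_0^1d(t)^2dt\lesssim\theta^2$.

For $s\le\frac12$, expanding the square shows that $\|\Phi-\mathsf P_s^*\Phi_s\|\le\theta$. Since $\mathsf P_s^*=\mathcal R\mathsf P_s\mathcal R$, it follows that

$$
\|\Phi-\Phi_{2s}\|\le\theta+d(s)+d(2s).
$$

Choose $0\le\chi\in C_c^\infty(0,1)$ with integral one, and set $\bar\Phi=\int\chi(t)\Phi_t\,dt$. Then $\mathcal L\bar\Phi=-\int\chi'(t)(\Phi_t-\Phi)\,dt$. Hence

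$$
\|\Phi-\bar\Phi\|+\|\mathcal L\bar\Phi\|+\|\nabla_p\bar\Phi\|\lesssim\theta.
$$

Let $f$ be the average of $\bar\Phi$ over $p$, so that $\|\bar\Phi-f\|\lesssim\theta$. We have

$$
\mathcal L^*(p\cdot V)=\delta_NV-\big(p\cdot\nabla V\,p-\operatorname{div}V\big)-p\cdot V.
$$

The last two terms have zero mean in $p$ and norm $O(\|V\|_1)$. Pairing with $\bar\Phi$ proves (3.2).

For any function $Z(\phi)$, stationarity gives

$$
\mathbb E[fZ]=\mathbb E\Big[\Phi(\phi_1,p_1)\int_0^1\chi(1-t)Z(\phi_t)\,dt\Big].
$$

Thus (3.3) follows from (3.1). ∎

### 3.3. The multi-scale test field

For $s\ge1$, let $K(s)$ be the dyadic number with $K(s)^2\le s<4K(s)^2$. Let $\beta$ be a Brownian motion in $E_N$ that is independent of $\phi$, and set

$$
S_s=\int_1^sP_{K(r)}\,dr,\qquad y_s=S_s\phi+\int_1^sP_{K(r)}\,d\beta_r .
$$

Both $S_s$ and $2S_s$ are $K(s)$-admissible. The conditional law of $\phi$ given $(y_r)_{r\le s}$ depends only on $y_s$, and $y_s/s\to\phi$. Hence $f_s=\mathbb E_{y_s}f$ is a martingale converging to $f$. By the filtering equation, its quadratic variation is $|u_s|^2ds$, where $u_s=\operatorname{Cov}_{y_s}(f,P_{K(s)}\phi)$.

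**Proposition 3.6.** *For sufficiently large $K_0$ and $s_0=K_0^2$,*

$$
b^2:=\|f-f_{s_0}\|^2=\int_{s_0}^\infty\|u_s\|^2ds\lesssim\theta^2+K_0^{-m}.
$$

*Proof.* At time $s$ we write $K=K(s)$. Let $\mathcal G_s$ be the event from Lemma 3.4, and define

$$
v_s=\mathbf 1_{\mathcal G_s}(A+S_s)^{-1}u_s,\qquad V_s=\mathbb E[v_s|\phi],\qquad U_s=\int_s^{s_1}V_r\,dr,
$$

where $s_1<\infty$ is arbitrary. The field $v_s$ is bounded, and $|v_s|\lesssim|u_s|/s$. In particular,

$$
\|U_s\|\lesssim\int_s^\infty\frac{\|u_r\|}{r}\,dr\lesssim b\qquad(s_0\le s\le s_1). \tag{3.4}
$$

*Step 1: The divergence.* By (2.2),

$$
\mathbb E[f\delta_LV_s]=\mathbb E[\mathbf 1_{\mathcal G_s}|u_s|^2]+\mathbb E[v_s\cdot\operatorname{Cov}_{y_s}(f,F_L)]+\mathbb E[f_s\,v_s\cdot\mathbb E_{y_s}D_L].
$$

By Lemma 3.4, the first term is $\|u_s\|^2+O(K^{-m})$ and the third is $O(K^{-m})$. Since $\mathbb E\operatorname{Var}_{y_s}(f)\le b^2$, the second is $O(K^{-6/5}\|u_s\|b)$. We use (3.3) to replace $\delta_L$ by $\delta_N$, and integrate in $s$. This gives

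$$
\int_{s_0}^{s_1}\|u_s\|^2ds\le\mathbb E[f\delta_NU_{s_0}]+CK_0^{-1/5}b^2+CK_0^{-m}. \tag{3.5}
$$

*Step 2: The gradient.* Fix $s$, and let $y'$ be an observation with multiplier $2S_s$. Let $\eta'\sim\mathcal N(0,S_s/2)$ be independent of $(\phi,y')$. Given $\phi$, the variable $y'/2+\eta'$ has the same law as $y_s$. Therefore

$$
\nabla V_{s,i}=\mathbb E[z_i(y')|\phi],\qquad z_i(y')=2\,\mathbb E_{\eta'}[v_{s,i}(y'/2+\eta')\,\eta'].
$$

By Bessel's inequality, $\sum_i|z_i|^2$ is bounded and has expectation $O(K^{-2}\|u_s\|^2)$. Let $D_L'$ be the variable $D_L$ associated with $y'$. We use Lemma 3.4 on the good event, and Hölder's inequality on its complement, to get

$$
\sum_i\|z_i\cdot D_L'\|^2\lesssim\|u_s\|^2+K^{-m}. \tag{3.6}
$$

Integration by parts under $\nu_N$ and (2.2) yield

$$
\sum_i\mathbb E[\nabla V_{s,i}\cdot\nabla U_{s,i}]=\sum_i\mathbb E[(z_i\cdot D'_L)U_{s,i}]+\mathbb E\Big[\sum_iU_{s,i}\nabla V_{s,i}\cdot(F_N-F_L)\Big].
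$$

The first two derivatives of $V_s$ are bounded by powers of $K$. By Corollary 3.3, the last term is therefore $O(K^{-m}\|U_s\|_1)$. Since $\partial_sU_s=-V_s$, (3.6) implies

$$
\big|\partial_s\|\nabla U_s\|^2\big|\lesssim\|u_s\|\|U_s\|+K^{-m}\|U_s\|_1.
$$

Let $Q=\sup_{s_0\le s\le s_1}\|\nabla U_s\|$, which is finite. By (3.4) and Hardy's inequality, $Q^2\lesssim b^2+K_0^{-m}(b+Q)$. Hence $\|U_{s_0}\|_1\lesssim b+K_0^{-m}$, uniformly in $s_1$.

*Step 3: Conclusion.* Insert this bound and (3.2) into (3.5), and let $s_1\to\infty$. We obtain

$$
b^2\lesssim\theta b+K_0^{-1/5}b^2+K_0^{-m}.
$$

For large $K_0$, this is the claim. ∎

### 3.4. Proof of the main theorem

*Proof of Theorem 1.2.* Fix a large $K_0$. There is $s\in[2s_0,3s_0]$ with $\|u_s\|^2\le b^2/s_0$. For this $s$, the multiplier $S_s$ is invertible on $E_{K_0}$, and $f_s=g(y_s)$ with $|g|\le1$ and $\nabla g=u_s$.

Let $\pi_{N,s}$ be the density of $y_s$, and let $\pi_s$ be the corresponding density when $\phi\sim\nu$. By Proposition 2.2 and tensorization, $\pi_s$ has Poincaré constant $O(K_0^4)$. It is also positive and continuous. Since $\nu_N\to\nu$ weakly, $\pi_{N,s}\to\pi_s$ locally uniformly in $(s,y)$.

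Let $\vartheta$ be a $1$-Lipschitz cutoff that equals one on $\{|y|\le R\}$ and vanishes outside $\{|y|\le R+1\}$. For large $N$, the two densities differ by at most a factor of two on its support. Applying the Poincaré inequality to $\vartheta g$ gives

$$
\operatorname{Var}(f_s)\lesssim K_0^4\big(\|u_s\|^2+\pi_s(|y|>R)+\pi_{N,s}(|y|>R)\big).
$$

Let $N\to\infty$ and then $R\to\infty$. Since $\operatorname{Var}(f)\le b^2+\operatorname{Var}(f_s)$, Lemma 3.5 and Proposition 3.6 yield

$$
\operatorname{Var}(\Phi)\le CK_0^2\big(\operatorname{Var}(\Phi)-\operatorname{Var}(\mathsf P_1^N\Phi)\big)+CK_0^{-m}+o_N(1).
$$

For fixed $K_0$, the last term is uniform over $|\Phi|\le1$. Iteration gives

$$
\operatorname{Var}(\mathsf P^N_t\Phi)\le\exp\big(-\lfloor t\rfloor/(CK_0^2)\big)+CK_0^{-m}+o_N(1).
$$

Choosing $K_0\sim t^{1/4}$ proves (i).

For (ii), we have $\mathbb E\|\phi^N_t-\phi^N_s\|_{H^{-7/4}}^2\lesssim|t-s|^2$, which gives tightness. Pass to a limit jointly with $W$. For fixed $L$, the map $F_L$ is continuous on $H^{-2}$. Test

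$$
(\partial_t^2+\partial_t+A)\phi+F_L(\phi)-\sqrt2\,\xi
$$

against $\chi(t)e_{-n}(x)$, with $\chi\in C_c^\infty$. By Proposition 3.1 and Fatou's lemma, the result is $O(L^{-1/500})$ in $L^2(\mathbb P)$. This proves that $\phi$ solves (1.1).

Finally, by the Markov property, (i) bounds the covariance of bounded continuous functionals of $(\phi^N_s)_{s\le0}$ and $(\phi^N_s)_{s\ge t}$. The bound passes to the limit, and then to indicator functions by approximation. ∎

## 4. Analytic aspects of the stochastic objects

### 4.1. Basic estimates

Fix $B$ and a scale $K$, and apply Proposition 2.1 with $R=K^\epsilon$. We set $\Psi=0$ on the exceptional event. This changes polynomials in $\phi_{K^B}$ of bounded degree, with polynomially bounded coefficients, by $O(K^{-\infty})$ in every $L^q$. We may therefore work with

$$
\phi=X+w,\qquad w=-Y+\Psi .
$$

We write $Z\lessapprox a$ if $\|Z\|_{L^q(\mathbb P)}\lesssim_{q,\epsilon}K^{C\epsilon}a$ for all $q<\infty$, where $C$ depends only on $B$. For a quantity that depends only on $(\phi,p)$, the loss $K^{C\epsilon}$ is an arbitrarily small power of $K$.

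Let $p$ be an independent standard Gaussian vector. An argument $t$ denotes the undamped linear evolution:

$$
X(t)=\cos(t\sqrt A)X+A^{-1/2}\sin(t\sqrt A)p,\qquad w(t)=\cos(t\sqrt A)w,\qquad\phi(t)=X(t)+w(t).
$$

We define $Y(t)$ and $\Psi(t)$ in the same way as $w(t)$.

Let $L\le K^B$. The $l$-th Fourier coefficients of $X_L$, $:\!X_L^2\!:$, $:\!X_L^3\!:$, and $Y$ have variances bounded by constant multiples of

$$
\langle l\rangle^{-2},\qquad\langle l\rangle^{-1},\qquad\log(2L),\qquad\langle l\rangle^{-4}, \tag{4.1}
$$

respectively; see [MWX]. Let $Q_R$ be smooth Littlewood–Paley projections. By (4.1) and hypercontractivity, for each $t$,

$$
\|Q_RX_L(t)\|_\infty\lessapprox R^{1/2},\quad\|Q_R:\!X_L(t)^2\!:\|_\infty\lessapprox R,\quad\|Q_RY_L(t)\|_\infty\lessapprox R^{-1/2}. \tag{4.2}
$$

We also have $\|\Psi_L(t)\|_{H^1}\lessapprox1$. These bounds remain valid if the fields are restricted to frequencies above a given scale. They imply $\|w_L(t)\|_{L^6\cap W^{1/2,3}}\lessapprox1$ and $|(1-P_R)w_L(t)|\lessapprox R^{-1/2}$. A dyadic decomposition also gives, for all $g$ simultaneously,

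$$
|P_K(:\!X_L^2\!:g)|\lessapprox\|g\|_*:=K|g|+\|g\|_{H^1},\qquad|P_K(X_Lg)|\lessapprox K^{1/2}\|g\|_{H^{1/2}}. \tag{4.3}
$$

We will expand products into homogeneous chaoses. The variance of each component is at most a constant times its value when the uncontracted factors are independent. Contracting a leg of $Y$ with $X(t)$ at frequency $j$ produces the factor

$$
\langle j\rangle^{-2}\cos(t\langle j\rangle)e^{s\langle j\rangle^2} \tag{4.4}
$$

inside the $s$-integral that defines $Y$.

**Lemma 4.1** (Expansion of the force). *Let $J\le K$, $L=\min(K^B,N)$, and $\psi=X_L+w_J$. Then*

$$
\big|P_K\big(F_L(\phi)-:\!\psi^3\!:\big)\big|\lessapprox KJ^{-1/2}.
$$

*Proof.* The difference is the projection of

$$
3:\!X_L^2\!:(w_L-w_J)+3X_L(w_L^2-w_J^2)+w_L^3-w_J^3+\gamma_L\phi_L.
$$

By (4.3) and the fractional Leibniz rule, all terms except the first are $\lessapprox K^{1/2}$. By (4.3), the contributions of $\Psi_L-\Psi_J$ and $Y_K-Y_J$ to the first term are $\lessapprox KJ^{-1/2}$.

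It remains to treat $:\!X_L^2\!:(Y_L-Y_K)$ at a frequency $|n|_\infty\le K$. We bound its three components.

- The fifth chaos has variance $\lesssim\sum_{|l|_\infty>K}\langle l\rangle^{-4}\langle n-l\rangle^{-1}\lesssim K^{-2}$.
- By (4.4), one contraction costs at most $\sum_j\langle j\rangle^{-2}(\langle j\rangle^2+K^2)^{-1}\lesssim K^{-1}$. Hence the third chaos has variance $\lesssim K^{-2}\log(2L)$.
- Two contractions cost $O(\log(2L))$. Hence the first chaos has variance $\lesssim\langle n\rangle^{-2}\log^2(2L)$.

Summing over $n$ gives a norm $\lessapprox K^{1/2}\le KJ^{-1/2}$. ∎

### 4.2. The resonance sum and the heat-wave objects

Let $M$ be large, with $K=2M\le N$. Let $J$ be the smallest dyadic number that is at least $M^{1/20}$, and let $|n|_\infty\le J$. Put

$$
\delta=\tfrac1{200},\qquad\tau=M^{-1+\delta},\qquad\operatorname{Av}g=\frac1\tau\int_0^\tau g(t)\,dt.
$$

The symbol $\sum^*$ denotes the sum over $j+k+l=n$ with $M<\max(|j|_\infty,|k|_\infty,|l|_\infty)\le2M$. At least two of these three frequencies are comparable to $M$.

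**Lemma 4.2.** *For any signs in $\Omega=\pm\langle j\rangle\pm\langle k\rangle\pm\langle l\rangle$,*

$$
\sum\nolimits^*\frac{1}{\langle j\rangle^2\langle k\rangle^2\langle l\rangle^2}\lesssim1,\qquad\sum\nolimits^*\frac{\langle\tau\Omega\rangle^{-1}}{\langle j\rangle^2\langle k\rangle^2\langle l\rangle^2}\lesssim M^{-\delta}\log^2M.
$$

*Proof.* Let the smallest frequency be $j$, with $\langle j\rangle\sim R$. This range contributes $O(R/M)$ to the first sum. That proves the first bound, and settles the range $R\lesssim J$ in the second.

If $R\gg J$, then $|n-j|\sim R$. By [BDNY, Lemma 5.1], for fixed $j$ there are $O(M^3/R)$ values of $k$ for which $\Omega$ lies in a given unit interval. Summing $\langle\tau\Omega\rangle^{-1}$ over the unit intervals costs $O(\tau^{-1}\log M)$. Each such $R$ therefore contributes $O((M\tau)^{-1}\log M)$. ∎

Define the cubic increment and its gradient by

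$$
\Xi(\phi)=(:\!\phi_{2M}^3\!:-:\!\phi_M^3\!:)\cdot e_{-n},\qquad Z(\phi)=3P_{2M}(:\!\phi_{2M}^2\!:e_{-n})-3P_M(:\!\phi_M^2\!:e_{-n}).
$$

**Lemma 4.3.** *For each $t$, $\Xi(\phi(t))\lessapprox1$. Moreover, $\operatorname{Av}\Xi(\phi(\cdot))\lessapprox M^{-\delta/2}$.*

*Proof.* We expand in powers of $w(t)$ and prove the averaged bound. The bound at a fixed time follows in the same way from the first sum in Lemma 4.2.

*Degree zero.* By Lemma 4.2, $\operatorname{Av}\Xi(X(\cdot))\lessapprox M^{-\delta/2}$.

*Degree one.* The average equals $\bar Z\cdot w$, where $\bar Z=\operatorname{Av}[\cos(t\sqrt A)Z(X(t))]$. Lemma 4.2 gives $\|\bar Z\|_{H^{-1}}\lessapprox M^{-\delta/2}$, which controls $\bar Z\cdot\Psi$. The heat-wave object $\bar Z\cdot Y$ has three components.

- The fifth chaos has variance $\lesssim\sum^*\langle j\rangle^{-2}\langle k\rangle^{-2}\langle l\rangle^{-4}\lesssim M^{-1}$.
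- By (4.4), one contraction costs $\lesssim M^{-2}\sum_{|j|_\infty\le2M}\langle j\rangle^{-2}\lesssim M^{-1}$. Hence the third chaos is $\lessapprox M^{-1}$.
- With two contractions, the time dependence is $\cos(t\langle j\rangle)\cos(t\langle k\rangle)\cos(t\langle l\rangle)$, and the heat integral costs at most $\langle l\rangle^{-2}$. By Lemma 4.2, the first chaos is $\lessapprox M^{-\delta}$.

*Degree two.* At a fixed time, we estimate $(X_{2M}w_{2M}^2-X_Mw_M^2)\cdot e_{-n}$. Split both factors of $w$ at frequency $J$. At least one of them must have frequency comparable to $M$. If the other has frequency above $J$, the contribution is $\lessapprox M^{1/2}M^{-1/2}J^{-1/2}$.

Otherwise, expand the low-frequency factor in Fourier series. Its coefficients have $\ell^1$-norm $\lessapprox J^{3/2}$. We are left with one low Fourier coefficient of a product of $X(t)$ and $w(t)$, both at frequencies comparable to $M$. The part containing $\Psi$ is $\lessapprox M^{-1/2}$. For the part containing $Y$, the fourth chaos has variance $O(M^{-3})$. The second chaos has variance $O(M^{-2})$, by (4.4). In total, the terms of degree two are $\lessapprox J^{-1/2}$.

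*Degree three.* These terms are $\lessapprox M^{-1/2}$, by the $L^2$-bound on $w_{2M}-w_M$ and the $L^6$-bound on $w$. ∎

## 5. Proof of the main estimates

### 5.1. The normal form and the counterterm

We keep the notation of Subsection 4.2 and set $L=\min(K^B,N)$. Define

$$
\zeta_{M,n}=(F_{2M}-F_M)\cdot e_{-n}=\Xi+(\gamma_{2M}-\gamma_M)\hat\phi(n),\qquad G(\phi,p)=\int_0^\tau\Big(1-\frac t\tau\Big)\Xi(\phi(t))\,dt.
$$

The function $G$ is a cubic polynomial in $(P_K\phi,P_Kp)$. By Lemma 4.3,

$$
\zeta_{M,n}\lessapprox1,\qquad G\lessapprox\tau. \tag{5.1}
$$

**Lemma 5.1** (Cancellation). *Let $\mathcal T_L=p\cdot\nabla_\phi-(A\phi+F_L)\cdot\nabla_p$. Then*

$$
\mathcal T_LG+\zeta_{M,n}\lessapprox M^{-\delta/2}.
$$

*Proof.* Integration by parts in $t$ gives $\mathcal T_LG=-\Xi+\operatorname{Av}\Xi(\phi(\cdot))-F_L\cdot\nabla_pG$. By Lemma 4.3, it suffices to show that

$$
F_L\cdot\nabla_pG-(\gamma_{2M}-\gamma_M)\hat\phi(n)\lessapprox M^{-\delta/2}. \tag{5.2}
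$$

*Step 1: Reduction to explicit objects.* We have

$$
\nabla_pG=\int_0^\tau\Big(1-\frac t\tau\Big)\frac{\sin(t\sqrt A)}{\sqrt A}Z(\phi(t))\,dt.
$$

The multiplier and the time integral together contribute at most $\tau^2$. Write $X'=(1-P_J)X$, and Wick order $X'$ with respect to its own variance. The Fourier coefficients of $\phi_J(t)$ have $\ell^1$-norm $\lessapprox J^2$. By Lemma 4.1,

$$
P_KF_L=P_K\big(:\!X_L'^3\!:+3:\!X_L'^2\!:\phi_J\big)+r_1,\qquad|r_1|\lessapprox MJ^{-1/2}.
$$

The two explicit terms have norms $\lessapprox M^{3/2}$ and $\lessapprox MJ^2$. Similarly, for $R\in\{M,2M\}$,

$$
:\!\phi_R(t)^2\!:\;=\;:\!X_R'(t)^2\!:+2X'_R(t)\phi_J(t)+r_2,\qquad|r_2|\lessapprox M^{1/2}J^{-1/2}.
$$

Accordingly, $\nabla_pG=I_2+I_1+I_0$, where

$$
|I_2|\lessapprox\tau^2M,\qquad|I_1|\lessapprox\tau^2M^{1/2}J^2,\qquad|I_0|\lessapprox\tau^2M^{1/2}J^{-1/2}.
$$

Up to an error $\lessapprox M^{2\delta}J^{-1/2}\le M^{-\delta}$, the quantity $F_L\cdot\nabla_pG$ therefore equals

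$$
:\!X_L'^3\!:\cdot\,I_2\;+\;:\!X_L'^3\!:\cdot\,I_1\;+\;3\big(:\!X_L'^2\!:\phi_J\big)\cdot I_2. \tag{5.3}
$$

*Step 2: At most one contraction.* Expand $\phi_J$ and $\phi_J(t)$ in Fourier series. Each coefficient multiplies a polynomial in $X'$, which we expand into chaoses. We factor out $\tau^2$.

Without contractions, (4.1) bounds the three variances by $\log(2L)$ times a sum of $\langle l-a\rangle^{-1}$ over $|l|\lesssim M$, for some $a\in\mathbb Z^3$. This is $O(M^2\log(2L))$.

A single contraction costs $\sum_{|j|_\infty\le2M}\langle j\rangle^{-2}\lesssim M$. It leaves one Fourier coefficient of a quadratic or cubic Wick product, whose variance is $O(\log(2L))$.

All these components together contribute $\lessapprox J^2\tau^2M$ to (5.3), which is acceptable.

*Step 3: Two contractions.* In the first term of (5.3), two contractions leave the factor $\hat X'(n)$, which vanishes. They cannot occur in the second term. In the third, they give $c\,\hat\phi(n)$, where

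$$
c=18\int_0^\tau\Big(1-\frac t\tau\Big)\sum\nolimits^*\mathbf 1\{|j|_\infty,|k|_\infty>J\}\frac{\cos(t\langle j\rangle)}{\langle j\rangle^2}\frac{\cos(t\langle k\rangle)}{\langle k\rangle^2}\frac{\sin(t\langle l\rangle)}{\langle l\rangle}\,dt.
$$

Removing the indicator changes $c$ by $O(\tau^2JM)$. We then symmetrize in $(j,k,l)$, as in [BDNY]. With

$$
\Gamma(n,t)=6\sum\nolimits^*\frac{\cos(t\langle j\rangle)\cos(t\langle k\rangle)\cos(t\langle l\rangle)}{\langle j\rangle^2\langle k\rangle^2\langle l\rangle^2},
$$

the resulting integral is

$$
-\int_0^\tau\Big(1-\frac t\tau\Big)\partial_t\Gamma(n,t)\,dt=\Gamma(n,0)-\operatorname{Av}\Gamma(n,\cdot).
$$

The average is $\lessapprox M^{-\delta}$ by Lemma 4.2.

It remains to compare $\Gamma(n,0)$ with $\Gamma(0,0)=\gamma_{2M}-\gamma_M$. Let $g_R(j)=\mathbf 1\{|j|_\infty\le R\}\langle j\rangle^{-2}$. Then

$$
\Gamma(\cdot,0)=6(g_{2M}-g_M)*(g_{2M}*g_{2M}+g_{2M}*g_M+g_M*g_M).
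$$

Translating the first factor by $n$ changes it by $O(|n|)$ in $\ell^1$. The second factor is $O(M^{-1})$ at frequencies comparable to $M$. Thus $\Gamma(n,0)=\Gamma(0,0)+O(J/M)$, and (5.2) follows. ∎

*Proof of Proposition 3.1.* We show that there is $M_0$, independent of $N$, such that

$$
\sup_{0\le t\le1}\Big\|\int_0^t\zeta_{M,n}(\phi_s)\,ds\Big\|\le M^{-1/500}\qquad(M_0\le M<N,\ |n|_\infty\le M^{1/20}). \tag{5.4}
$$

The proposition follows by summing over $M\ge L$, using (5.1) for $M<M_0$.

We argue by downward induction on $M$. With $K=2M$ and $L=\min(K^B,N)$, set

$$
\rho_t=P_K\int_0^t(F_N-F_L)(\phi_s)\,ds.
$$

If $L=N$, then $\rho=0$, and this starts the induction. Otherwise, interpolate between (5.4) at the scales $M'\ge L$ and the $L^{24}$-bound in (5.1). This gives

$$
\|\rho_t\|_{L^{12}(\mathbb P)}\lesssim M^3L^{-c_0}
$$

for an absolute $c_0>0$. By choosing $B$ large, we make this smaller than any prescribed negative power of $M$.

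Apply Itô's formula to $G(\phi_t,p_t+\rho_t)$. The shift by $\rho_t$ replaces $F_N$ by $F_L$ in the drift. Next, remove $\rho$ from the arguments of $G$ and its derivatives. The coefficients of $G$, and the moments of $P_K\phi$, $P_Kp$, and $P_KF_L$, are bounded by a power of $M$ that does not depend on $B$. For a sufficiently large absolute $B$, the error is therefore $O(M^{-1})$ in $L^2(\mathbb P)$. Up to this error,

$$
G(\phi_t,p_t)-G(\phi_0,p_0)=\int_0^t(\mathcal T_LG+\mathcal OG)\,ds+\sqrt2\int_0^t\nabla_pG\cdot dW.
$$

Since $G$ has degree at most three in the Gaussian variable $p$, we have $\|\mathcal OG\|+\|\nabla_pG\|\lesssim\|G\|$. By stationarity, (5.1), and Lemma 5.1, the left-hand side of (5.4) is $O(M^{-1/450})$. The implicit constant is independent of $M_0$. Taking $M_0$ large closes the induction. ∎

### 5.2. Conditional concentration

*Proof of Proposition 3.2.* The moment bound follows from Lemma 4.1 with $J=1$, together with (4.1) and (4.3).

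Let $v(y)\in E_K$ be a measurable choice of a top unit eigenvector of $\operatorname{Cov}_y(P_KF_L)$. It suffices to find a function $a(y)$ such that

$$
F_L(\phi)\cdot v(y)-a(y)\lessapprox K^{3/4}. \tag{5.5}
$$

Indeed, conditional Jensen then gives $\|\operatorname{Cov}_y(P_KF_L)\|_{\rm op}\lessapprox K^{3/2}$, and Markov's inequality applies. In the following, $\Lambda$ denotes factors of the form $K^{C\epsilon}$, and we discard events of probability $O(K^{-\infty})$.

*Step 1: A Lipschitz extension.* Let $\mathcal C$ be the set of $\psi\in E_L$ such that

$$
\|Q_R\psi\|_\infty\le\Lambda R^{1/2},\qquad\|Q_R:\!\psi^2\!:\|_\infty\le\Lambda R\qquad\text{for all }R.
$$

For $\psi,\psi'\in\mathcal C$ and $g=\psi-\psi'$, we have

$$
:\!\psi^3\!:-:\!\psi'^3\!:\;=\tfrac32\big(:\!\psi^2\!:+:\!\psi'^2\!:\big)g-\tfrac12g^3.
$$

As in (4.3), the $P_K$-projection of the first term has norm at most $\Lambda\|g\|_*$. The same holds for the second term, because

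$$
\|g\|_{L^6}\le\sum_R|Q_Rg|^{1/3}\|Q_Rg\|_\infty^{2/3}\le\Lambda\|g\|_{H^1}^{1/3}.
$$

Thus $\psi\mapsto\;:\!\psi^3\!:\cdot\,v(y)$ is $\Lambda$-Lipschitz on $\mathcal C$ with respect to $\|\cdot\|_*$. Let $\Theta_y$ be its McShane extension to $E_L$.

By admissibility, $\|\cdot\|_*$ is equivalent to the Cameron–Martin norm for the covariance $\mathsf C=(A+S)^{-1}$. Define $a(y)$ as the mean of $\Theta_y$ under $\mathcal N(\mathsf Cy,\mathsf C)$.

*Step 2: A deterministic shift.* Let $J\sim K^{1/2}$, and fix $h\in E_J$ with $|h|\le\Lambda$. Suppose for the moment that $y=S(X+h)+\eta$. Given $y$, the field $X_L+h$ then has law $\mathcal N(\mathsf Cy+\mathsf CAh,\mathsf C)$. Moreover,

$$
\|\mathsf CAh\|_*\lesssim K^{-1}J^2|h|\lesssim\Lambda.
$$

Gaussian concentration gives, for $\lambda\ge1$,

$$
\mathbb P_h\big(|\Theta_y(X_L+h)-a(y)|>\Lambda\lambda\big)\le2e^{-c\lambda^2}. \tag{5.6}
$$

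*Step 3: The random shift.* We return to the true observation $y=S(X+w)+\eta$. Choose a $K^{-10B}$-net in $\{h\in E_J:|h|\le\Lambda\}$ with at most $\exp(CK^{3/2}\log K)$ elements. Let $h$ be the point of the net closest to $w_J$. Outside a negligible event, the following three statements hold:

$$
X_L+h\in\mathcal C,\qquad|S^{1/2}(w-h)|\le r:=\Lambda K^{3/4},\qquad|F_L(\phi)\cdot v(y)-\Theta_y(X_L+h)|\le\Lambda K^{3/4}. \tag{5.7}
$$

The first follows from (4.2) and Bernstein's inequality. In the square $:\!(X_L+h)^2\!:$, only interactions of two frequencies $R'\gg R$ with output frequency $R$ need comment. The products $XY$ and $Y^2$ contribute $\lessapprox1$. The products $X\Psi$ and $Y\Psi$ contribute $\lessapprox R^{3/2}R'^{-1/2}$, and $\Psi^2$ contributes $\lessapprox R^3R'^{-2}$. All of these are at most $R$.

The second statement follows from $|P_Kw-w_J|\lessapprox J^{-1/2}$. The third follows from the first and Lemma 4.1.

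Now condition on $(X,w)$, and shift $\eta$ by $S(w-h)$. On the event where the second statement in (5.7) holds, the Cameron–Martin density has $L^2$-norm at most $e^{r^2/2}$. We apply Cauchy–Schwarz and (5.6), and sum over the net. The probability that this event occurs and that $|\Theta_y(X_L+h)-a(y)|>\Lambda\lambda$ is at most

$$
2\exp\big(CK^{3/2}\log K+r^2/2-c\lambda^2/2\big).
$$

This is negligible for $\lambda=K^\epsilon r$. Together with (5.7), it proves the bound in (5.5) outside a negligible event. On that event we use Hölder's inequality, since $F_L(\phi)$ and $a(y)$ have polynomially bounded moments. This proves (5.5). ∎
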